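\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sph}{\mathbb S}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Sy}{\mathrm{Sp}}
\newcommand{\PU}{\mathrm{PU}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}

\title[An aspherical 3-manifold with no real projective structure]{The nonexistence of real projective and other geometric structures on an aspherical 3-manifold}
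\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
A real projective structure on a manifold is a geometric structure modeled on real projective space.
Every closed $3$-manifold carrying one of Thurston's geometries has such a structure after passing to a cover of degree at most two, and so do many toroidal $3$-manifolds.

We construct a closed, orientable, aspherical $3$-manifold $N$ that has no real projective structure, convex or not.
More generally, we prove that $N$ has no $(G,X)$-structure for any connected Lie group $G$ acting transitively on a $3$-manifold $X$.
The manifold $N$ is the union of a trefoil knot exterior and a twisted interval bundle over the Klein bottle.
Both results come from a study of the representations of $\pi_1(N)$ of dimension at most four, combined with a characteristic class of the Klein bottle.
\end{abstract}

\maketitle

\tableofcontents

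\section{Introduction}\label{sec:intro}

Write $\Sph^d$ for the sphere of rays in $\R^{d+1}$, on which $\SL_\pm(d+1,\R)$ acts by projective transformations.
A \textit{real projective structure} on a $d$-manifold identifies the manifold locally with $\Sph^d$, so that any two identifications differ locally by an element of this group.
Using $\RP^d$ and $\PGL(d+1,\R)$ gives the same notion.
If we use instead an arbitrary Lie group $G$ acting transitively on a connected manifold $X$, we obtain the \textit{$(G,X)$-structures} of Ehresmann \cite{Ehresmann}; see \cite{GoldmanBook}.

Much of the work on real projective structures in dimension three concerns their deformation spaces.
For Coxeter $3$-orbifolds, Vinberg's theory \cite{Vinberg} describes these spaces by explicit polynomial conditions.
Marquis \cite{Marquis} determined them for truncation polytopes, and Choi--Hodgson--Lee \cite{CHL} and Choi--Lee \cite{ChoiLee} studied them near a hyperbolic structure.
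Building on \cite{Choi}, Choi and Park \cite{ChoiPark} treated orderable polytopes of normal type other than cones over polygons.
They showed that the deformation space is then a smooth manifold of known dimension, unless it is empty.

For closed $3$-manifolds there is no substitute for Vinberg's conditions.
A developing map need not be injective, and a holonomy representation need not be discrete or faithful.
As a result, even the most basic property of the deformation space, whether it is empty, is hard to decide.

\begin{question}\label{q:main}
Does every closed, orientable, irreducible $3$-manifold admit a real projective structure?
If not, does it at least admit a $(G,X)$-structure for some connected Lie group $G$?
\end{question}

There is substantial evidence on the positive side.
The eight geometries of Thurston have projective models \cite{Molnar}, so each closed geometric $3$-manifold has a real projective structure on a cover of degree at most two.
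Benoist \cite{Benoist} and Ballas--Danciger--Lee \cite{BDL} found real projective structures on many manifolds with a nontrivial JSJ decomposition.
The search for one homogeneous geometry that describes such a manifold as a whole, rather than piece by piece, is a motivation of \cite{BDL}.

On the negative side, Cooper and Goldman \cite{CooperGoldman} proved that $\RP^3\#\RP^3$ has no real projective structure.
That manifold is reducible, its fundamental group is virtually cyclic, and it has a flat conformal structure.
Goldman \cite{Goldman83} and Kapovich \cite{Kapovich} found aspherical $3$-manifolds with no flat conformal structure.
In dimensions at least four, the rational Pontryagin classes exclude real projective structures on many aspherical manifolds (see \cite{RSS}), but these classes vanish in dimension three.
To our knowledge, no irreducible closed $3$-manifold without a real projective structure was known.

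We answer both parts of Question~\ref{q:main} in the negative with a single manifold.
Let $M$ be the exterior of the trefoil knot, and let $m,h\in\pi_1(\partial M)$ be a meridian and a regular Seifert fiber, oriented so that $h$ is homologous to $m^6$ in $M$.
Let $Q$ be the orientable interval bundle over the Klein bottle, so that
\[
\pi_1(Q)=\langle s,t\mid tst^{-1}=s^{-1}\rangle,
\qquad
\pi_1(\partial Q)=\langle s,t^2\rangle .
\]
We define $N:=M\cup Q$ by gluing the boundary tori so that
\begin{equation}\label{eq:gluing}
m=t^2,\qquad h=st^2 .
\end{equation}
Then $N$ is closed, orientable, irreducible, and aspherical.

\begin{theorem}\label{thm:projective}
The manifold $N$ admits no real projective structure.
\end{theorem}

No convexity or completeness is assumed in Theorem~\ref{thm:projective}.
The same is true of the following stronger statement, which also excludes, for example, flat conformal, spherical CR, and flag structures.

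\begin{theorem}\label{thm:all}
Let $G$ be a connected Lie group acting transitively on a $3$-manifold $X$.
Then $N$ admits no $(G,X)$-structure.
\end{theorem}

Both theorems rest on a property of the group $\Gamma:=\pi_1(N)$.
We call a homomorphism into a Lie group \textit{bounded} if its image has compact closure.

\begin{theorem}\label{thm:reps}
The group $\Gamma$ has the following properties.
\begin{enumerate}[\upshape(i)]
\item Every homomorphism from $\Gamma$ to $\GL(2,\CC)$ or to $\Sy(4,\CC)$ is bounded.
\item If the flat vector bundle over $N$ associated with $\rho:\Gamma\to\SL(4,\R)$ has vanishing second Stiefel--Whitney class, then $\rho$ has finite image.
\end{enumerate}
\end{theorem}

The hypothesis in (ii) cannot be dropped; see Example~\ref{ex:unbounded}.
It holds for the holonomy of any real projective structure, since orientable $3$-manifolds are parallelizable.

The idea of gluing Seifert pieces so that few representations survive is due to Motegi \cite{Motegi}, who used it for $\SL(2,\CC)$.
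Button \cite{Button} found a graph manifold whose group has no faithful representation of dimension four.
Since a holonomy representation may have a large kernel, we need to control the unfaithful representations as well.
We do this by comparing the generalized eigenspaces of $h$, which are preserved by $\pi_1(M)$, with those of $s$, which are permuted by $t$.

\subsection{Outline of the Paper}

Section~\ref{sec:structures} collects two standard facts about geometric structures, and Section~\ref{sec:manifold} describes $N$ and its two pieces.
Section~\ref{sec:reps} studies the representations of $\Gamma$ and proves Theorem~\ref{thm:reps}.
Section~\ref{sec:proofs} proves Theorems~\ref{thm:projective} and~\ref{thm:all}.
Section~\ref{sec:example} gives an example and some open questions.

\section{Geometric structures and flat bundles}\label{sec:structures}

In this section, we recall how a geometric structure constrains its holonomy.

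A $(G,X)$-structure on a connected manifold $Z$, with $G$ acting effectively, determines a \textit{holonomy representation} $\rho:\pi_1(Z)\to G$ and a $\rho$-equivariant local diffeomorphism $D:\widetilde Z\to X$, called the \textit{developing map}.
We will also consider equivariant submersions onto spaces of lower dimension.

Since $\widetilde Z$ is simply connected, an equivariant submersion to $X$ lifts to the universal cover of $X$.
The lift is equivariant under a homomorphism into the group of all lifts of elements of $G$.
In the same way, an equivariant submersion to $\RP^d$ lifts to $\Sph^d$, with holonomy in $\SL_\pm(d+1,\R)$.
We denote by $E_\rho$ the flat vector bundle associated with a linear representation $\rho$, and by $\underline\R$ the trivial line bundle.

\begin{lemma}\label{lem:tangent}
Let $D:\widetilde Z\to\Sph^d$ be a submersion, equivariant under $\rho:\pi_1(Z)\to\SL_\pm(d+1,\R)$.
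Let $F\subset TZ$ be the subbundle defined by $\ker dD$.
Then
\[
TZ\oplus\underline\R\cong F\oplus E_\rho .
\]
\end{lemma}

\begin{proof}
The map $D$ selects a ray in each fiber of $E_\rho$, and these rays span a trivial line subbundle $\ell$.
The derivative of $D$ identifies $TZ/F$ with $\Hom(\ell,E_\rho/\ell)\cong E_\rho/\ell$.
\end{proof}

\begin{lemma}\label{lem:bounded}
Let $Z$ be a closed aspherical $3$-manifold.
Let a Lie group $L$ act on a connected manifold $Y$ of dimension $2$ or $3$ with $\pi_3(Y)\neq0$.
If $\rho:\pi_1(Z)\to L$ is bounded, then there is no $\rho$-equivariant submersion $D:\widetilde Z\to Y$.
\end{lemma}

\begin{proof}
Suppose that $D$ exists.
By averaging, $Y$ has a $\rho$-invariant Riemannian metric.
Choose a metric on the subbundle $F\subset TZ$ defined by $\ker dD$, choose a complement of $F$, and pull the metric of $Y$ back to that complement.
Declaring the two subbundles orthogonal gives a metric on $Z$ for which $D$ is a Riemannian submersion.

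A Riemannian submersion from a complete manifold to a connected one is a fiber bundle \cite{Hermann}.
Here the total space is contractible, and the fibers have dimension at most one.
The homotopy exact sequence then gives $\pi_3(Y)=0$, a contradiction.
\end{proof}

\section{The manifold $N$}\label{sec:manifold}

In Sections~\ref{sec:trefoil} and~\ref{sec:klein}, we record what is needed about the two pieces of $N$.
In Section~\ref{sec:group}, we turn to the group $\Gamma$.
Throughout the paper, we use the same letter for a group element and for its image in a quotient or a representation.

\subsection{The trefoil group}\label{sec:trefoil}

The group $B:=\pi_1(M)$ is the braid group on three strands.
We use the standard description
\[
B=\langle a,b\mid a^2=b^3\rangle,\qquad h=a^2=b^3,\qquad m=b^{-1}a .
\]
The element $h$ is central, $m$ normally generates $B$, and $\{m,h\}$ is a basis of $\pi_1(\partial M)$.
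The abelianization of $B$ is generated by $m$, and in it
\begin{equation}\label{eq:abelian}
a=m^3,\qquad b=m^2,\qquad h=m^6 .
\end{equation}
Imposing $m^2=1$ on $B$ gives the symmetric group $S_3$, in which $h=1$.

\begin{lemma}\label{lem:finite}
A quotient of $B$ is finite if its abelianization is finite and $m^4$ is central in it.
\end{lemma}

\begin{proof}
Modulo its center, such a group is a quotient of $\langle a,b\mid a^2,\,b^3,\,(b^{-1}a)^4\rangle\cong S_4$.
By a theorem of Schur, a group whose center has finite index has a finite commutator subgroup.
\end{proof}

Parts (i)--(iii) of the next lemma are well known; see \cite{TubaWenzl}.
We include the short proofs.

\begin{lemma}\label{lem:modules}
Let $U$ be a finite-dimensional complex $B$-module.
\begin{enumerate}[\upshape(i)]
\item If $\dim U=1$, then $h=m^6$.
\item If $U$ is irreducible and $\dim U=2$, then $h$ is the scalar $-(\det m)^3$, and $m$ is not a scalar.
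\item If $U$ is irreducible and $\dim U=3$, then $h$ is the scalar $(\det m)^2$.
\item Suppose that all composition factors of $U$ have dimension one, and that $m^2$ has only one eigenvalue on each generalized eigenspace of $h$. Then $B$ acts on $U$ through its abelianization.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) follows from \eqref{eq:abelian}.
In (ii) and (iii), the element $h$ is a scalar $x$ by Schur's lemma, so $a$ and $b$ are diagonalizable.
By \eqref{eq:abelian}, we have $\det a=(\det m)^3$ and $\det b=(\det m)^2$.

In (ii), neither $a$ nor $m$ is a scalar, since otherwise the image of $B$ would be abelian.
Thus the eigenvalues of $a$ are the two square roots of $x$, and $\det a=-x$.

In (iii), the element $a$ has an eigenspace of dimension at least two.
If $b$ also had one, then $a$ and $b$ would have a common eigenvector.
Thus the eigenvalues of $b$ are the three cube roots of $x$, and $\det b=x$.

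In (iv), the generalized eigenspaces of $h$ are submodules, so we may assume that $h$ has only one eigenvalue.
By \eqref{eq:abelian}, $b$ and $m^2$ agree on each composition factor.
Hence $b=\beta\exp(n)$ for a scalar $\beta$ and a nilpotent $n$.
Then $h=\beta^3\exp(3n)$, so $b$ is a polynomial in $h$ and commutes with $a$.
\end{proof}

\subsection{Flat bundles over the Klein bottle}\label{sec:klein}

The manifold $Q$ deformation retracts onto a Klein bottle, and $H_1(Q;\Z)=(\Z/2)s\oplus\Z t$.

\begin{lemma}\label{lem:klein}
Let $\rho:\pi_1(Q)\to\GL(4,\R)$ be a representation with $s=\operatorname{diag}(1,1,-1,-1)$.
Suppose that $t$ has positive determinant on both eigenspaces of $s$.
Then $w_2(E_\rho)\neq0$.
\end{lemma}

\begin{proof}
Join $t$ to the identity in the connected group $\GL^+(2,\R)\times\GL^+(2,\R)$, keeping $s$ fixed.
Since $s^2=1$, this is a path of representations.
Therefore $E_\rho\cong\underline\R^2\oplus\lambda\oplus\lambda$, where $\lambda$ is the line bundle whose class $w:=w_1(\lambda)$ satisfies $w(s)=1$ and $w(t)=0$.
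It follows that $w_2(E_\rho)=w^2$.
The square of a class in $H^1(Q;\Z/2)$ is its Bockstein, so it vanishes exactly when the class lifts to $H^1(Q;\Z/4)$.
The class $w$ does not lift, because $s$ has order two in homology.
\end{proof}

\subsection{The fundamental group}\label{sec:group}

Both $M$ and $Q$ are orientable, irreducible, and aspherical, and each has a connected incompressible boundary.
Hence $N$ is orientable, irreducible, and aspherical.
By \eqref{eq:gluing}, the group $\Gamma$ is generated by $B$ and $t$, subject to
\[
t^2=m,\qquad tst^{-1}=s^{-1},\qquad\text{where } s=hm^{-1}\in B .
\]
Set $h':=tht^{-1}=s^{-1}m$.
The elements $m,s,h,h'$ commute with one another, $t$ commutes with $m$, and
\begin{equation}\label{eq:hh}
hh'=m^2,\qquad h(h')^{-1}=s^2 .
\end{equation}

In the abelianization of $\Gamma$, we have $s=m^5=t^{10}$ and $s^2=1$.
Thus $H_1(N;\Z)\cong\Z/20$, and $H_2(N;\Z)=0$ by Poincar\'e duality.

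\begin{lemma}\label{lem:lift}
Every homomorphism $\Gamma\to\PGL(n,\CC)$ lifts to $\GL(n,\CC)$.
\end{lemma}

\begin{proof}
The obstruction lies in $H^2(\Gamma;\CC^*)=\Hom(H_2(N;\Z),\CC^*)=0$.
\end{proof}

\begin{lemma}\label{lem:quotients}
Let $\overline\Gamma$ be a quotient of $\Gamma$, and let $\overline B$ be the image of $B$.
\begin{enumerate}[\upshape(i)]
\item If $\overline B$ is abelian, then $\overline\Gamma$ is finite cyclic. This is the case if $s$ is central in $\overline\Gamma$.
\item If $s^2=1$ in $\overline\Gamma$, then $\overline B$ is finite, and $t$ has finite order and commutes with $s$ and $h$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $\overline B$ is abelian, then it is generated by $m=t^2$.
So $\overline\Gamma$ is generated by $t$, and it is a quotient of $\Z/20$.
If $s$ is central, then the normal generator $m=s^{-1}h$ is central in $\overline B$, so $\overline B$ is abelian.

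Now suppose that $s^2=1$.
Then $m^2=h^2$ is central in $\overline B$, and $m^{10}=1$ in the abelianization of $\overline B$.
By Lemma~\ref{lem:finite}, $\overline B$ is finite.
The assertions about $t$ follow from the defining relations.
\end{proof}

\section{Representations of dimension at most four}\label{sec:reps}

In this section, we prove Theorem~\ref{thm:reps}.
Section~\ref{sec:weights} sets up the notation and states a trichotomy for complex representations.
Section~\ref{sec:cases} proves the trichotomy, and Section~\ref{sec:consequences} applies it to real and symplectic representations.

\subsection{Weights}\label{sec:weights}

Let $V$ be a finite-dimensional complex $\Gamma$-module.
Let $V_{\sigma,y}$ be the intersection of the generalized $\sigma$-eigenspace of $s$ and the generalized $y$-eigenspace of $m$.
We call $(\sigma,y)$ a \textit{weight} of multiplicity $\dim V_{\sigma,y}$.
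The defining relations of $\Gamma$ give
\begin{equation}\label{eq:swap}
V=\bigoplus V_{\sigma,y},\qquad tV_{\sigma,y}=V_{\sigma^{-1},y}.
\end{equation}
Since $h=sm$ is central in $B$, the generalized eigenspaces of $h$, namely
\[
W_x:=\bigoplus_{\sigma y=x}V_{\sigma,y},
\]
are $B$-submodules.
By a \textit{factor} we always mean a composition factor for the action of $B$.
Each factor of $V$ belongs to a single $W_x$.
By Lemma~\ref{lem:modules}(i),
\begin{equation}\label{eq:one}
\sigma=y^5\quad\text{for the weight $(\sigma,y)$ of a one-dimensional factor.}
\end{equation}

\begin{proposition}\label{prop:trichotomy}
Let $V$ be a complex $\Gamma$-module with $\dim V\leq4$.
If $\dim V=4$, assume that $\det s=1$.
Then one of the following holds.
\begin{enumerate}[\upshape(I)]
\item $s^2=1$.
\item $\dim V=4$, the representation is bounded, and the weights are
\[
(i,y),\quad(-i,y),\quad(\eta,iy),\quad(\eta,-iy)
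\]
for some $y\in\CC^*$ and $\eta\in\{\pm1\}$.
\item $\dim V=4$, and the representation has finite image.
\end{enumerate}
\end{proposition}

\subsection{The three cases}\label{sec:cases}

We keep the hypotheses of Proposition~\ref{prop:trichotomy}.
Let $\nu$ be the number of eigenvalues of $s$ different from $\pm1$, counted with multiplicity.
By \eqref{eq:swap}, $\nu$ is $0$, $2$, or $4$.
The proposition follows from the next three lemmas.

\begin{lemma}\label{lem:zero}
If $\nu=0$, then \textup{(I)} holds.
\end{lemma}

\begin{proof}
The point is to exclude Jordan blocks.
We first reduce to an extension of a two-dimensional factor by itself, and then compute a trace over the dual numbers in two ways.

By \eqref{eq:swap}, $t$ preserves every $V_{\sigma,y}$, so each $W_x$ is a $\Gamma$-submodule.
Fix $W=W_x$.
Its weights have the form $(\eta,\eta x)$ with $\eta=\pm1$, so $x^2$ is the only eigenvalue of $m^2$ on $W$.

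If all factors of $W$ have dimension one, then $B$ acts through its abelianization by Lemma~\ref{lem:modules}(iv).
Then $s=m^5$ commutes with $t$, and $s^2=1$ on $W$.
If $h$ is a scalar on $W$, then $h'=h$, and $s^2=1$ on $W$ by \eqref{eq:hh}.
We assume that neither case occurs and derive a contradiction.

The map $\varepsilon:=x^{-1}h-1$ is a nonzero nilpotent endomorphism of the $B$-module $W$.
Let $j\geq1$ be maximal with $\varepsilon^j\neq0$.
The module $\varepsilon^jW$ is contained in $\ker\varepsilon^j$ and is isomorphic to $W/\ker\varepsilon^j$.
Hence some factor of $W$ occurs twice.
Since some factor has dimension at least two, $W=V$ has dimension four, and the dimensions of its factors are $(2,1,1)$ or $(2,2)$.

Suppose that they are $(2,1,1)$.
The two one-dimensional factors are isomorphic, and Lemma~\ref{lem:modules}(i) gives $x=x^6$.
Let $\eta_1,\eta_2$ be the eigenvalues of $s$ on the two-dimensional factor.
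Lemma~\ref{lem:modules}(ii) gives $x=-\eta_1\eta_2x^6$.
Therefore $\det s=\eta_1\eta_2=-1$, contrary to the hypothesis.

Suppose that they are $(2,2)$.
Then $\ker\varepsilon=\varepsilon W$, so $W$ is a free module of rank two over $R:=\CC[\varepsilon]/(\varepsilon^2)$, and $B$ acts $R$-linearly.
For the rest of the proof, traces and determinants are taken over $R$.
The map
\[
\varepsilon':=t\varepsilon t^{-1}=x^{-1}h'-1
\]
is $R$-linear and has square zero.
Its reduction modulo $\varepsilon$ is nilpotent, so $\tr\varepsilon'\in\CC\varepsilon$.
It follows that $2\det\varepsilon'=(\tr\varepsilon')^2-\tr(\varepsilon'^2)=0$, and hence
\[
\det h=x^2(1+2\varepsilon),\qquad \det h'=x^2(1+\tr\varepsilon').
\]
By \eqref{eq:abelian} and \eqref{eq:hh}, we have $\det h=(\det m)^6=(\det h\cdot\det h')^3$.
Comparing the coefficients of $\varepsilon$ gives
\begin{equation}\label{eq:trace}
\tr\varepsilon'=-\tfrac43\,\varepsilon .
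\end{equation}

The Cayley--Hamilton identity now reads $(\tr\varepsilon')\,\varepsilon'=0$, so $\varepsilon'$ vanishes modulo $\varepsilon$.
Thus $m^2=hh'$ acts as the scalar $x^2$ on the irreducible $B$-module $W/\varepsilon W$.
Since $m$ is not a scalar on this module, both $x$ and $-x$ are eigenvalues of $m$.
Therefore $W=V_{1,x}\oplus V_{-1,-x}$, where each summand is $t$-invariant and is free of rank one over $R$.

On either summand, $\varepsilon'=c\varepsilon$ for some $c\in\CC$.
Since $t^2$ commutes with $\varepsilon$, we have $\varepsilon=t^2\varepsilon t^{-2}=c^2\varepsilon$, so $c=\pm1$.
Hence $\tr\varepsilon'\in\{0,\pm2\varepsilon\}$, which contradicts \eqref{eq:trace}.
\end{proof}

\begin{lemma}\label{lem:two}
If $\nu=2$, then \textup{(II)} holds.
\end{lemma}

\begin{proof}
There are weights $(\sigma,y)$ and $(\sigma^{-1},y)$ of multiplicity one with $\sigma^2\neq1$.
Let $U$ and $U'$ be the factors in which they occur.
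These are different factors, since $h$ acts on them by the different scalars $x=\sigma y$ and $x'=\sigma^{-1}y$.
Every other weight of $U$ has the form $(\eta,\eta x)$ with $\eta=\pm1$.
By Lemma~\ref{lem:modules}, we have $x=y^6$, $x=-(\eta xy)^3$, or $x=(x^2y)^2$ when $\dim U$ is $1$, $2$, or $3$, respectively.
These equations can be written as
\begin{equation}\label{eq:three}
\begin{aligned}
\sigma^{-1}y^5&=1 &&\text{if }\dim U=1,\\
\sigma^{2}y^5&=-\eta &&\text{if }\dim U=2,\\
\sigma^{3}y^5&=1 &&\text{if }\dim U=3.
\end{aligned}
\end{equation}
The same equations hold for $U'$, with $\sigma^{-1}$ in place of $\sigma$ and a sign $\eta'$ in place of $\eta$.

If $\dim U'=1$, then $y^5=\sigma^{-1}$, and each line of \eqref{eq:three} gives $\sigma^2=1$.
This is impossible, and by symmetry so is $\dim U=1$.
Hence $\dim U=\dim U'=2$, and $V=U\oplus U'$ with $U=W_x$ and $U'=W_{x'}$.
The hypothesis $\det s=1$ says that $\eta=\eta'$.
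Then $\sigma^2y^5=-\eta=\sigma^{-2}y^5$, so $\sigma=\pm i$ and $y^5=\eta$.
This gives the list of weights in (II).

The four weights are distinct, so $m$ is diagonalizable.
Thus $m^4$ is the scalar $y^4$, which is a root of unity.
By Lemma~\ref{lem:finite}, $B$ has finite image.
Choose $B$-invariant positive definite Hermitian forms on $U$ and $U'$, and give $V$ their orthogonal sum.
The four weight lines are then mutually orthogonal.

Rescale the form on $U'$ so that $t:V_{\sigma,y}\to V_{\sigma^{-1},y}$ is an isometry.
Since $t^2=m$ is unitary, $t$ is then an isometry on each of the four weight lines.
As $t$ permutes these lines, $\Gamma$ acts by unitary transformations.
\end{proof}

\begin{lemma}\label{lem:four}
If $\nu=4$, then \textup{(III)} holds.
\end{lemma}

\begin{proof}
The weights form two pairs $(\sigma_1^{\pm1},y_1)$ and $(\sigma_2^{\pm1},y_2)$, where $\sigma_j^2\neq1$.
The two weights of a pair give different eigenvalues of $h$, so $\dim W_x\leq2$ for every $x$.
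By \eqref{eq:one}, they cannot both come from one-dimensional factors.
Hence some $U=W_x$ is an irreducible $B$-module of dimension two.
It contains one weight from each pair.
By \eqref{eq:swap}, $tU$ is the sum of the other generalized eigenspaces of $h$.
Thus $V=U\oplus tU$, and $tU$ is a $B$-submodule.

Since $t$ commutes with $m$, the element $m$ has the same determinant $\delta$ on $U$ and on $tU$.
Lemma~\ref{lem:modules}(ii) gives $x=-\delta^3$.
If $tU$ were irreducible, then $h$ would act on it by the same scalar $x$, which is false.
So the factors of $tU$ have dimension one.

On $tU$ we have $h'=x$, and hence $m^2=xh$ by \eqref{eq:hh}.
By Lemma~\ref{lem:modules}(iv), $B$ acts on $tU$ through its abelianization.
In particular, $h=m^6$ on $tU$, so $m^4=x^{-1}$ on $tU$, and therefore also on $U$.
Taking determinants gives $\delta^4=x^{-2}=\delta^{-6}$.
Thus $x$ is a root of unity, and $B$ has finite image by Lemma~\ref{lem:finite}.

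Let $\Gamma'$ be the subgroup generated by $B$ and $t^{-1}Bt$.
Since $t^2\in B$, it is normal of index at most two in $\Gamma$, and it preserves $U$ and $tU$.
The image of $B$ in $\GL(tU)$ is generated by $m$, so the image of $t^{-1}Bt$ in $\GL(U)$ is generated by $m$ as well.
Hence $\Gamma'$ and $B$ have the same finite image in $\GL(U)$.
Conjugating by $t$, we see that $\Gamma'$ also has finite image in $\GL(tU)$.
\end{proof}

\subsection{Real and symplectic representations}\label{sec:consequences}

\begin{proof}[Proof of Theorem~\ref{thm:reps}]
We treat the three target groups in turn.
Whenever $s^2=1$, we write $V_\pm$ for the $(\pm1)$-eigenspaces of $s$.
In that case, Lemma~\ref{lem:quotients}(ii) shows that $B$ has finite image, and that $t$ has finite order and preserves $V_+$ and $V_-$.

\smallskip
\noindent\textit{The group $\GL(2,\CC)$.}
Proposition~\ref{prop:trichotomy} gives $s^2=1$.
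If $s$ is a scalar, then the image is finite by Lemma~\ref{lem:quotients}(i).
Otherwise, choose a $B$-invariant positive definite Hermitian form.
The lines $V_+$ and $V_-$ are orthogonal, and $t$ acts on each by a root of unity.
So the form is $\Gamma$-invariant.

\smallskip
\noindent\textit{The group $\Sy(4,\CC)$.}
By Proposition~\ref{prop:trichotomy}, we may assume that $s^2=1$.
Then $h$ is diagonalizable, and its eigenspaces are $\Gamma$-submodules.
If they all have dimension at most two, then the representation is bounded by the previous case and Lemma~\ref{lem:quotients}(i).

Otherwise $h=\pm1$, because $x$ and $x^{-1}$ have the same multiplicity as eigenvalues of a symplectic transformation, and $\pm1$ have even multiplicity.
Then $m^2=h^2=1$.
Hence $B$ acts through $S_3$, so that $h=1$ and $s=m$.
By Lemma~\ref{lem:quotients}(i), we may assume that the two-dimensional irreducible representation $U$ of $S_3$ occurs in $V$.
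Every invariant bilinear form on $U$ is symmetric, so $U$ has even multiplicity in a symplectic representation.
Thus $V=U\otimes\CC^2$ and $V_\pm=U_\pm\otimes\CC^2$, where $U_\pm$ are the eigenlines of $m$ in $U$.

The plane $V_+$ is symplectic and $t^2=1$ on it, so $t=\pm1$ on $V_+$.
On $V_-$, the element $t$ has complementary eigenlines $U_-\otimes\ell_1$ and $U_-\otimes\ell_2$.
It follows that $U\otimes\ell_1$ and $U\otimes\ell_2$ are complementary $\Gamma$-submodules of dimension two.
Both are bounded by the previous case.

\smallskip
\noindent\textit{The group $\SL(4,\R)$.}
We apply Proposition~\ref{prop:trichotomy} to the complexification.
In case (III) there is nothing to prove.

Case (II) does not occur.
Indeed, the set of weights is invariant under complex conjugation, so $y$ is real.
Then $\R^4$ is the sum of the $t$-invariant planes $\ker(s^2+1)$ and $\ker(s-\eta)$.
On the first plane, $s$ is a complex structure and $t$ is antilinear, so $t$ has negative determinant.
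On the second, $t^2$ has the nonreal eigenvalues $\pm iy$, so $t$ has positive determinant.
This contradicts $\det t=1$.

In case (I), we show that $s$ is a scalar; the image is then finite by Lemma~\ref{lem:quotients}(i).
If $s$ is not a scalar, then $\det s=1$ implies that its eigenspaces in $\R^4$ are two planes.
The determinants of $t$ on these planes have the same sign.
They cannot be positive, by Lemma~\ref{lem:klein} and the hypothesis $w_2(E_\rho)=0$.
So they are negative, and $t$, having finite order, is a reflection on each plane.
Then $m=t^2=1$, so $B$ acts trivially and $s=1$, a contradiction.
\end{proof}

\section{The proofs of the main theorems}\label{sec:proofs}

In Section~\ref{sec:projective}, we prove Theorem~\ref{thm:projective}.
In Section~\ref{sec:models}, we reduce an arbitrary homogeneous geometry to a short list of models.
In Section~\ref{sec:all}, we exclude each model and obtain Theorem~\ref{thm:all}.
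We use throughout that $TN$ is trivial, as is the tangent bundle of any orientable $3$-manifold.

\subsection{Real projective structures}\label{sec:projective}

\begin{proof}[Proof of Theorem~\ref{thm:projective}]
Suppose that $N$ has a real projective structure, with holonomy $\rho:\Gamma\to\SL_\pm(4,\R)$.
By Lemma~\ref{lem:tangent}, the bundle $E_\rho\cong TN\oplus\underline\R$ is trivial.
Hence $\rho$ takes values in $\SL(4,\R)$, and $w_2(E_\rho)=0$.
By Theorem~\ref{thm:reps}(ii), $\rho$ has finite image.
This contradicts Lemma~\ref{lem:bounded}.
\end{proof}

\subsection{Reduction to four families of models}\label{sec:models}

The next lemma is a form of Lie's classification of primitive transformation groups in dimension at most three \cite{Lie}.
We include a proof because we need real groups and possibly disconnected stabilizers.
The proof uses the following theorem of Borel and Tits \cite[Proposition~3.1]{BorelTits}: in a connected semisimple algebraic group over $\R$, the normalizer of a nontrivial unipotent $\R$-subgroup lies in a proper parabolic $\R$-subgroup.

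\begin{lemma}\label{lem:models}
Let $G$ be a connected Lie group acting transitively on a $3$-manifold $X$, and let $Z$ be a connected manifold with a $(G,X)$-structure.
Then there are a homomorphism $\rho:\pi_1(Z)\to L$ and a $\rho$-equivariant submersion $\widetilde Z\to Y$, where $(L,Y)$ is one of the following:
\begin{enumerate}[\upshape(a)]
\item $L=\PGL(d+1,\R)$ and $Y=\RP^d$, with $d\in\{1,2,3\}$;
\item $L=\PGL(2,\CC)$ and $Y=\CP^1$;
\item $L=\SO_0(4,1)$ or $\SO_0(3,2)$, and $Y\subset\RP^4$ is the quadric of isotropic lines;
\item $L=\PU(2,1)$, and $Y$ is the boundary of the unit ball in $\CC^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first pass to a smallest homogeneous quotient of $\widetilde X$.
We then show that this quotient is an affine space, has constant curvature, or covers a flag manifold.

We may assume that $G$ is simply connected.
Write $X=G/H$, and let $H_0$ be the identity component of $H$.
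The developing map lifts to $\widetilde X=G/H_0$.
The lift is equivariant under a homomorphism into the group $\Lambda$ of transformations
\[
gH_0\mapsto g_1\,g\,g_2^{-1}H_0,\qquad g_1\in G,\quad g_2\in H .
\]

Let $\mathfrak h\subset\mathfrak g$ be the Lie algebras of $H$ and $G$.
Choose $\mathfrak p$ maximal among the proper $\Ad(H)$-invariant subalgebras of $\mathfrak g$ containing $\mathfrak h$.
Let $\mathfrak n$ be the largest ideal of $\mathfrak g$ contained in $\mathfrak p$, and set $\mathfrak g'=\mathfrak g/\mathfrak n$ and $\mathfrak p'=\mathfrak p/\mathfrak n$.
Let $G'$ be the simply connected group with Lie algebra $\mathfrak g'$, and let $H'\subset G'$ be the image of $H$.
Then $\mathfrak p'$ contains no nonzero ideal of $\mathfrak g'$.
Moreover, the only $\Ad(H')$-invariant subalgebras containing $\mathfrak p'$ are $\mathfrak p'$ and $\mathfrak g'$.

The normalizer of $\mathfrak p'$ is such a subalgebra, so $\mathfrak p'$ is zero or equals its normalizer.
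In either case, the corresponding connected subgroup $P'\subset G'$ is closed.
The manifold $X':=G'/P'$ is simply connected, of dimension $d\in\{1,2,3\}$.
The group $\Lambda$ acts on it, and the natural map $\widetilde X\to X'$ is a $\Lambda$-equivariant submersion.
It therefore suffices to find a local diffeomorphism $X'\to Y$ that is equivariant under a homomorphism $\Lambda\to L$.

We note that (a) holds if $\Lambda$ preserves a flat affine structure on $X'$, or a pseudo-Riemannian metric of constant curvature.
Indeed, $X'$ then develops equivariantly into $\R^d$ or into a nonzero level set of a quadratic form on $\R^{d+1}$.
Each of these maps to $\RP^d$ by an equivariant local diffeomorphism.

\smallskip
\noindent\textit{Case 1: $\mathfrak g'$ is not simple, or $\mathfrak p'=0$.}
Ideals of $\mathfrak g'$ are $\Ad(H')$-invariant because $G'$ is connected.
Thus $\mathfrak a+\mathfrak p'=\mathfrak g'$ for every nonzero ideal $\mathfrak a$.
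If $\mathfrak a$ commutes with a nonzero ideal $\mathfrak b$, then $\mathfrak a\cap\mathfrak p'$ is normalized by $\mathfrak b+\mathfrak p'=\mathfrak g'$, so it is zero.
If $\mathfrak g'$ is not simple, it has a nonzero abelian ideal or two commuting simple ideals.
So in Case~1 there is always an ideal $\mathfrak a$, abelian or simple, with $\mathfrak g'=\mathfrak a\oplus\mathfrak p'$ as vector spaces.

All orbits in $X'$ of the corresponding connected normal subgroup $A$ are open.
Since $X'$ is simply connected and $\dim A=d$, the group $A$ acts simply transitively.
The group $\Lambda$ normalizes this action, so it acts on $X'\cong A$ by compositions of translations and automorphisms.
If $\mathfrak a$ is abelian, these maps are affine.
If $\mathfrak a$ is simple, then $d=3$, and they preserve the Killing metric on $A$, which has constant curvature.
In both cases we obtain (a).

\smallskip
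In the remaining cases, $\mathfrak g'$ is simple and $\mathfrak p'\neq0$.
Let $\mathbf P$ be the normalizer of $\mathfrak p'$ in the adjoint algebraic group of $\mathfrak g'$.
Its group of real points has Lie algebra $\mathfrak p'$ and contains $\Ad(H')$.

\smallskip
\noindent\textit{Case 2: $\mathbf P$ is reductive.}
The Killing form of $\mathfrak g'$ is then nondegenerate on $\mathfrak p'$.
It therefore induces a $\Lambda$-invariant pseudo-Riemannian metric on $X'$, and $\mathfrak g'$ acts faithfully by Killing fields.
Hence $d<\dim\mathfrak g'\leq d(d+1)/2$.
A real simple Lie algebra of dimension at most six has dimension three or six, so $\dim\mathfrak g'=d(d+1)/2$.
Thus the metric has constant curvature, and we obtain (a).

\smallskip
\noindent\textit{Case 3: $\mathbf P$ has a nontrivial unipotent radical.}
By the theorem of Borel and Tits, $\mathbf P$ lies in a proper parabolic $\R$-subgroup, which we may take to be maximal.
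By the choice of $\mathfrak p$, the Lie algebra of this subgroup is $\mathfrak p'$.
Thus $X'$ covers the real flag manifold $Y$ of $\Ad(G')$-conjugates of $\mathfrak p'$, and $\Lambda$ acts on $Y$ through $\Ad(G')$.

If $\mathfrak g'$ is a complex Lie algebra, then $Y$ has complex dimension one, which gives (b).
Otherwise, $Y$ is a real form of a flag variety of a complex simple Lie algebra, of complex dimension $d\leq3$.
The only such varieties are the projective spaces $\CP^d$ (where $\CP^3$ occurs for both $\mathfrak{sl}_4$ and $\mathfrak{sp}_4$), the quadric in $\CP^4$ for $\mathfrak{so}_5$, and the variety of full flags for $\mathfrak{sl}_3$.
Their real forms with real points give (a), (c), (d), and the manifold of full flags in $\R^3$.
The last one does not occur, since its parabolic subalgebra is not maximal.
\end{proof}

\subsection{Arbitrary homogeneous geometries}\label{sec:all}

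\begin{proof}[Proof of Theorem~\ref{thm:all}]
Suppose that $N$ has a $(G,X)$-structure.
Let $\rho:\Gamma\to L$ and $D:\widetilde N\to Y$ be given by Lemma~\ref{lem:models}.
If $\dim Y\geq2$, then $Y$ is covered by $\Sph^2$, $\Sph^3$, or $\Sph^2\times\R$, so $\pi_3(Y)\neq0$.
In those cases, by Lemma~\ref{lem:bounded}, we reach a contradiction as soon as $\rho$ is shown to be bounded.

\smallskip
\noindent\textit{Model \textup{(a)}.}
We lift $D$ to $\Sph^d$ and $\rho$ to $\SL_\pm(d+1,\R)$.
The case $d=3$ is Theorem~\ref{thm:projective}.

If $d=2$, then Lemma~\ref{lem:tangent} gives a line bundle $F$ such that $F\oplus E_\rho$ is trivial.
Hence $F\cong\det E_\rho$, and the representation $\rho\oplus\det\rho:\Gamma\to\SL(4,\R)$ has a trivial associated bundle.
It has finite image by Theorem~\ref{thm:reps}(ii).

If $d=1$, then $\rho$ is bounded by Theorem~\ref{thm:reps}(i), so it preserves a Riemannian metric on the circle.
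Lifting once more gives a submersion $f:\widetilde N\to\R$ that is equivariant under an isometric action of $\Gamma$ on $\R$.
The isometry group of $\R$ is a closed subgroup of $\GL(2,\R)$, so this action is bounded as well.
It therefore fixes a point, which we take to be $0$.
Then $f^2$ descends to $N$ and has a positive maximum.
The derivative of $f$ vanishes there, a contradiction.

\smallskip
\noindent\textit{Model \textup{(b)}.}
The homomorphism $\rho$ is bounded by Lemma~\ref{lem:lift} and Theorem~\ref{thm:reps}(i).

\smallskip
\noindent\textit{Model \textup{(c)}.}
Let $E=E_\rho$ be the flat bundle of rank five.
The local diffeomorphism $D$ defines an isotropic line subbundle $\ell\subset E$ and an isomorphism $TN\cong\Hom(\ell,\ell^\perp/\ell)$.
Since $TN$ is trivial and $E/\ell^\perp\cong\ell^*\cong\ell$, the bundle $E$ is a sum of five copies of $\ell$.
As $L$ is connected, $w_1(\ell)=w_1(E)=0$.
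Thus $E$ is trivial.

Embed $L$ in $\SO(5,\CC)$ so that its maximal compact subgroup is the standard subgroup $\SO(4)$ or $\SO(3)\times\SO(2)$ of $\SO(5)$.
The obstruction to lifting $\rho$ to $\mathrm{Spin}(5,\CC)\cong\Sy(4,\CC)$ is then $w_2(E)$, which vanishes.
The lift is bounded by Theorem~\ref{thm:reps}(i), and hence so is $\rho$.

\smallskip
\noindent\textit{Model \textup{(d)}.}
By Lemma~\ref{lem:lift} and Proposition~\ref{prop:trichotomy}, we have $s^2=1$ in $\PU(2,1)$.
By Lemma~\ref{lem:quotients}(ii), the image of $B$ is finite, and the image of $\pi_1(Q)$ is finite and abelian.
Every finite subgroup of $\PU(2,1)$ fixes a point of the ball.
After a conjugation, we may therefore assume that $s$ and $t$ act on the ball by diagonal matrices in $\mathrm U(2)$.

If $s$ is the identity, then $\rho$ has finite image by Lemma~\ref{lem:quotients}(i).
If $s=\operatorname{diag}(-1,-1)$, then the origin is the only fixed point of $s$ in the ball.
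The image of $B$ contains $s$ and has a fixed point, so it fixes the origin.
Thus $\rho(\Gamma)\subset\mathrm U(2)$, and $\rho$ is bounded.

Finally, suppose that $s$ has eigenvalues $1$ and $-1$.
The group $\mathrm U(2)$ acts linearly on $Y=\Sph^3\subset\R^4$.
Restricting $D$ to the universal cover of $Q$ and applying Lemma~\ref{lem:tangent}, we see that the flat bundle of $\pi_1(Q)\to\mathrm U(2)\subset\SL(4,\R)$ is isomorphic to $TQ\oplus\underline\R$, and so is trivial.
On the other hand, $t$ acts by a rotation on each of the two real eigenplanes of $s$.
This contradicts Lemma~\ref{lem:klein}.
\end{proof}

\section{An example and further questions}\label{sec:example}

In this section, we show that the Stiefel--Whitney class is needed in Theorem~\ref{thm:reps}, and we indicate what our results leave open.

\begin{example}[An unbounded representation in $\SL(4,\R)$]\label{ex:unbounded}
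Let $B$ act through $S_3$ on
\[
\R^4=U\oplus\R_{\mathrm{triv}}\oplus\R_{\mathrm{sign}},
\]
where $U$ is the real irreducible representation of dimension two.
Then $h=1$, and $s=m$ is an involution with eigenplanes $V_+=U_+\oplus\R_{\mathrm{triv}}$ and $V_-=U_-\oplus\R_{\mathrm{sign}}$.
Let $t$ act as the identity on $V_+$ and as an arbitrary complex structure $J$ on $V_-$.
Then $t^2=m$ and $tst^{-1}=s^{-1}$, so we obtain a representation $\rho_J:\Gamma\to\SL(4,\R)$.

The lines $U_-$ and $\R_{\mathrm{sign}}$ are orthogonal for every $B$-invariant inner product.
The lines $U_-$ and $JU_-$ are orthogonal for every $t$-invariant one.
Hence $\rho_J$ is unbounded whenever $JU_-\neq\R_{\mathrm{sign}}$.
By Lemma~\ref{lem:klein}, all these representations have $w_2\neq0$.
\end{example}

Our arguments depend on the particular gluing \eqref{eq:gluing}, and they do not pass to finite covers of $N$.
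We also used the connectedness of $G$ in Lemma~\ref{lem:models}; for example, it excludes antiholomorphic transformations in model (d).
The following questions remain open.

\begin{question}
Are there infinitely many closed aspherical $3$-manifolds with no real projective structure?
Does some finite cover of $N$ have such a structure?
Does Theorem~\ref{thm:all} remain true for disconnected Lie groups?
\end{question}

\end{document}
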